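\documentclass[a4paper,reqno,11pt]{amsart}

\usepackage{fullpage}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand\bp{\begin{proof}}
\newcommand\ep{\end{proof}}
\newcommand\ee{\nopagebreak\mbox{\ }\hfill$\diamond$}

\newcommand\C{\mathbb{C}}
\newcommand\N{\mathbb{N}}
\newcommand\R{\mathbb{R}}
\newcommand\T{\mathbb{T}}
\newcommand\Z{\mathbb{Z}}
\newcommand\CC{\mathcal{C}}
\newcommand\DD{\mathcal{D}}
\newcommand\JJ{\mathcal{J}}
\newcommand\PP{\mathcal{P}}
\newcommand\WW{\mathcal{W}}
\newcommand\ZZ{\mathcal{Z}}
\newcommand\Ad{\operatorname{Ad}}
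\newcommand\Fix{\operatorname{Fix}}
\newcommand\Ind{\operatorname{Ind}}
\newcommand\Prim{\operatorname{Prim}}
\newcommand\Sub{\operatorname{Sub}}
\newcommand\Ml{M_{\mathrm{loc}}}

\begin{document}

\title{The ideal structure of noncommutative crossed products by exact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Given any action of a countable exact group $\Gamma$ on any separable C$^*$-algebra $A$, we describe the primitive ideal space of $A\rtimes_r\Gamma$ together with its topology, and hence the lattice of all ideals, in terms of $A$ and reduced twisted C$^*$-algebras of subgroups of $\Gamma$. Every primitive ideal is produced by Mackey's construction from an irreducible representation of $A$ and a projective representation of its stabilizer, and closures are detected by limits of products of matrix coefficients of these two representations. No type I, regularity, outerness or amenability assumptions are needed, while exactness is necessary.

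For torsion-free hyperbolic groups the primitive ideal space is obtained from the quasi-orbit space by replacing certain points with circles, as in Hong--Szyma\'nski's theorem on graph algebras. We also answer in the negative a question of Christensen and Neshveyev on induction from representatives of quasi-orbits.
\end{abstract}

\maketitle

\section*{Introduction}

One of the oldest problems about crossed products is to read off their ideals from the underlying dynamics. Let a countable group $\Gamma$ act on a separable C$^*$-algebra $A$. The model for a solution is the theory of Mackey~\cite{Mac}, transferred to crossed products by Takesaki~\cite{Tak1}. One takes an irreducible representation $\pi$ of $A$, tensors it with a suitable irreducible projective representation $\tau$ of the stabilizer $\Gamma_\pi$ of its equivalence class, and induces the result. If $A$ is of type~I and the orbits in its spectrum are locally closed, this gives all irreducible representations of the crossed product. Without these assumptions it usually does not.

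Effros and Hahn~\cite{EH} proposed to classify the primitive ideals instead. Their conjecture, proved for amenable groups by Sauvageot~\cite{Sau} and Gootman--Rosenberg~\cite{GR}, says that every primitive ideal is induced from the stabilizer $\Gamma_P$ of some $P\in\Prim A$. For commutative $A$ this leads to group C$^*$-algebras. For noncommutative $A$ it leads only to the algebras $(A/P)\rtimes\Gamma_P$, so it gives no information when, for example, $A$ is simple. Work on noncommutative crossed products has therefore concentrated on conditions that rule out ideals not detected by $A$. Such conditions were found by Olesen and Pedersen~\cite{OP}, Kishimoto~\cite{Kis}, Archbold and Spielberg~\cite{AS} and Sierakowski~\cite{Sie}, and more recently by Kennedy and Schafhauser~\cite{KS} and Geffen and Ursu~\cite{GU}.

To pass from the primitive ideals to all ideals one also needs the Jacobson topology. This part of the problem goes back to Glimm~\cite{Gli}, Fell~\cite{Fel} and Baggett~\cite{Bag}. For commutative $A$ it was solved by Williams~\cite{Wil} when the stabilizers lie in one abelian subgroup, and by Echterhoff and Emerson~\cite{EE} for proper actions. Christensen and Neshveyev solved it for amenable \'etale groupoids whose isotropy groups are abelian~\cite{CN2} or have local polynomial growth~\cite{CN3}. In~\cite{CN4}, which is our starting point, they allow larger isotropy groups provided that only a central part of them affects the ideals, and they point out that a general description of the topology is lacking. For noncommutative coefficients and general groups, the descriptions known to us require strong assumptions, such as properness of the action and continuous trace~\cite{EW}.

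In this paper we solve both parts of the problem for all separable $A$ and all exact $\Gamma$, taking as given the representation theory of reduced twisted group C$^*$-algebras. For $P\in\Prim A$, let $N_P$ be the group of elements of $\Gamma$ that fix the class of \emph{every} irreducible representation with kernel $P$. We call it the \emph{inertia group} of $P$. It carries a Mackey cocycle $\sigma_P$, and Mackey's construction defines a map
\begin{equation}\tag{$*$}\label{eq:intro}
\Ind\colon\{(P,J): P\in\Prim A,\ J\in\Prim C^*_r(N_P,\sigma_P)\}\to\Prim(A\rtimes_r\Gamma).
\end{equation}
Our first main result, Theorem~\ref{thm:set}, is that this map is surjective. Thus Mackey's construction reaches every primitive ideal, however badly it fails for irreducible representations. This property characterizes exactness of $\Gamma$.

The second main result, Theorem~\ref{thm:top}, describes the topology. The ideal induced from $(\pi,\tau)$ lies in the closure of the ideals induced from an invariant set $\Omega$ of such pairs if and only if $\tau$ is weakly contained in the representation of $\Gamma_\pi$ defined by a function of the form
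$$
g\mapsto\lim_n\,(\pi_n(a_g)U_{n,g}\xi_n,\xi_n)\,(\tau_n(g)\eta_n,\eta_n),\qquad(\pi_n,\tau_n)\in\Omega.
$$
Here $\xi_n$ and $\eta_n$ are unit vectors, the states of $A$ defined by $\xi_n$ converge to a fixed vector state of~$\pi$, the unitaries $U_{n,g}$ implement the action of $\Gamma_{\pi_n}$, the elements $a_g\in A$ are fixed normalizing factors, and the $n$th term is zero for $g\notin\Gamma_{\pi_n}$. The induced representations have disappeared from this condition: the first factor involves only the action on $A$, and the second only a twisted group algebra. For commutative $A$ the first factor merely records the limit of the stabilizers, and the criterion has the form found in~\cite{CN3}. In general this factor carries information that cannot be recovered from the spectrum, the stabilizers and their cocycles.

Together the two theorems classify all ideals of $A\rtimes_r\Gamma$. They also apply, up to Morita equivalence, to reduced C$^*$-algebras of separable Fell bundles over exact groups. The answer is especially simple when $\Gamma$ is torsion-free and hyperbolic, for instance free. Then the primitive ideals correspond to the quasi-orbits in $\Prim A$, except that each discrete orbit with infinite cyclic inertia groups contributes a circle. So the picture found by Hong and Szyma\'nski~\cite{HS} for graph algebras, and extended in~\cite{CN4} to a class of Exel--Pardo algebras, holds for every action of such a group on a separable C$^*$-algebra.

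\smallskip

There are four sections. Section~\ref{sec:prelim} contains the preliminaries. We adapt there the isotropy fibers of ideals introduced in~\cite{CN1}, and we deduce from~\cite{OP} that $N_P$ is the stabilizer of a generic irreducible representation with kernel $P$. The inertia groups are analogues of the groups of X-inner automorphisms in the theory of prime ideals of algebraic crossed products~\cite{Pas}. Similar subgroups have been used for C$^*$-algebras in~\cite{Rie,KS,GU}.

Section~\ref{sec:fields} contains the result that replaces amenability: a representation of $A\rtimes_r\Gamma$ is weakly contained in the one induced from its restriction to an equivariant field of subgroups. For amenable systems and fields of stabilizers, statements of this kind are a step in the proofs of the Effros--Hahn conjecture~\cite{Sau,Ren}. For exact groups we use an invariant mean on the part of a measurable boundary that is fixed by the subgroups.

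In Section~\ref{sec:main} we apply this result twice, to prove the two main theorems, and then describe the ideal lattice.

Section~\ref{sec:appl} treats simple coefficient algebras, group extensions and hyperbolic groups. We finish by showing that in~\eqref{eq:intro} one cannot restrict $P$ to a set of representatives of the quasi-orbits. This answers both parts of~\cite[Question~1.10]{CN4} in the negative.

\bigskip

\section{Preliminaries}\label{sec:prelim}

Throughout the paper $\Gamma$ is a countable exact group, $\alpha$ is an action of $\Gamma$ on a separable C$^*$-algebra~$A$, and $B:=A\rtimes_r\Gamma$, with canonical unitaries $u_g\in M(B)$. We write representations of $B$ as covariant pairs. Representations are nondegenerate, ideals are closed and two-sided, $\otimes$ is the minimal tensor product, $\iota$ is the identity map and $\omega_\xi:=(\cdot\,\xi,\xi)$. We write $\pi\prec\rho$ if $\ker\rho\subset\ker\pi$.

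The primitive ideal space of any C$^*$-algebra is a Baire space. For a separable algebra it is second countable, every prime ideal is primitive, and the pure state space is Polish~\cite[Section~4.3]{Ped2}. We will repeatedly use the following two consequences, as well as a result of Fell.
\begin{enumerate}
\item[(F1)] Given countably many essential ideals of a nonzero C$^*$-algebra, there is an irreducible representation that vanishes on none of them.
\item[(F2)] Every primitive ideal $I$ of a separable C$^*$-algebra has a \emph{test sequence}, that is, a sequence of ideals $L_n\not\subset I$ such that every ideal not contained in $I$ contains some $L_n$.
\item[(F3)] A pure state that vanishes on $\bigcap_i\ker\pi_i$ is a weak$^*$ limit of vector states of the representations~$\pi_i$~\cite[3.4.2]{Dix}.
\end{enumerate}

\subsection{Exact groups and boundary maps}\label{ssec:exact}
Since $\Gamma$ is exact, it has an amenable action on a compact metrizable space $Y$~\cite[Section~5.1]{BO}, which we fix. Thus there are finitely supported maps $\mu_i\colon\Gamma\to C(Y)_+$, $i\in\N$, such that
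\begin{equation}\label{eq:reiter}
\sum_s\mu_i(s)=1\quad\text{and}\quad\Big\|\sum_s|\mu_i(gs)-g\cdot\mu_i(s)|\Big\|\xrightarrow[i\to\infty]{}0\quad(g\in\Gamma).
\end{equation}

The action of every subgroup $\Lambda\subset\Gamma$ on $Y$ is also amenable. Let $\sigma$ be a normalized $\T$-valued $2$-cocycle on $\Lambda$. For every $\Lambda$-C$^*$-algebra $D$, the full and reduced $\sigma$-twisted crossed products of $D\otimes C(Y)$ by $\Lambda$ coincide, and for $D=\C$ they are nuclear. For $\sigma=1$ this is~\cite[Theorem~4.3.4]{BO}, and the general case follows by tensoring with the compact operators. In particular, $C:=C^*_r(\Lambda,\sigma)$ embeds into a nuclear algebra and is therefore locally reflexive. By~\cite{EHa}, see also~\cite[Chapter~9]{BO}, it follows that
\begin{equation}\label{eq:locref}
\ker\big(D\otimes C\to D\otimes(C/J)\big)=D\otimes J
\end{equation}
for every ideal $J\subset C$ and every C$^*$-algebra $D$. We denote the generators of $C$ by $w_g$, so that $w_gw_h=\sigma(g,h)w_{gh}$. A family of unitaries satisfying these relations is called a $\sigma$-representation.

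\begin{defn}
Let $V$ be a $\sigma$-representation of $\Lambda$ on $H$ that normalizes a C$^*$-algebra $D\subset B(H)$. A \emph{boundary map} for $(D,V)$ is a unital completely positive map $\Phi\colon C(Y)\to D'$ such that $\Phi(g\cdot f)=V_g\Phi(f)V_g^*$ for all $g\in\Lambda$ and $f\in C(Y)$.
\end{defn}

Such maps are a standard tool for reduced crossed products, see, e.g.,~\cite{BEW}. Given $\Phi$, consider the Stinespring space $\tilde H:=C(Y)\otimes_\Phi H$. It carries commuting representations of $C(Y)$ and $D$, the second one given by $d\mapsto1\otimes d$. Both are covariant for the $\sigma$-representation $f\otimes\xi\mapsto(g\cdot f)\otimes V_g\xi$. The subspace $H=1\otimes H$ reduces the actions of $D$ and $\Lambda$, and on it they are the original ones. We call $\tilde H$ the \emph{dilation} of $H$.

\begin{lemma}\label{lem:boundary}
With $\Lambda$ and $\sigma$ as above, the following properties hold:
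\begin{enumerate}
\item if $(\pi,V)$ is a representation of a reduced twisted crossed product $D\rtimes_{r,\sigma}\Lambda$, then $(\pi(D),V)$ has a boundary map;
\item if a $\sigma$-representation $V$ commutes with $D\subset B(H)$ and $(D,V)$ has a boundary map, then $w_g\mapsto V_g$ defines a representation $\tau$ of $C^*_r(\Lambda,\sigma)$, and multiplication extends to a homomorphism $D\otimes\tau(C^*_r(\Lambda,\sigma))\to B(H)$.
\end{enumerate}
\end{lemma}

\bp
(1) After adjoining a unit we may assume that $D$ is unital. By Arveson's theorem the representation extends to a unital completely positive map on $(D\otimes C(Y))\rtimes_{r,\sigma}\Lambda$. Its multiplicative domain contains $D\rtimes_{r,\sigma}\Lambda$, so its restriction to $C(Y)$ is a boundary map.

(2) On the dilation, $D$ commutes with a representation of the nuclear algebra $C(Y)\rtimes_{r,\sigma}\Lambda$. We thus get a representation of their minimal tensor product. Restrict it to the subalgebra $D\otimes C^*_r(\Lambda,\sigma)$ and the subspace $H$. The result vanishes on $D\otimes\ker\tau$, and it remains to apply~\eqref{eq:locref}.
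\ep

\subsection{Mackey pairs and fibers of ideals}
For an irreducible representation $\pi$ of $A$ on $H_\pi$, put $\Gamma_\pi:=\{g\in\Gamma:\pi\circ\alpha_g\cong\pi\}$. For $g\in\Gamma_\pi$ choose unitaries $U_g$ such that $\pi\circ\alpha_g=(\Ad U_g)\circ\pi$ and $U_e=1$. Then $U_gU_h=\overline{\sigma(g,h)}U_{gh}$ for a cocycle $\sigma$, and we put
$$
C_\pi:=C^*_r(\Gamma_\pi,\sigma).
$$
Another choice of $U_g$ only rescales the generators $w_g$, leaving $U_g\otimes w_g$ unchanged. The unitary $\xi\otimes\delta_h\mapsto U_h\xi\otimes\delta_h$ on $H_\pi\otimes\ell^2(\Gamma_\pi)$ transforms the regular covariant pair defined by $\pi$ into $(\pi\otimes1,U\otimes w)$. Composing with the conditional expectation $B\to A\rtimes_r\Gamma_\pi$, we get a completely positive contraction
$$
\Theta_\pi\colon B\to B(H_\pi)\otimes C_\pi,\qquad
\Theta_\pi(au_g)=\begin{cases}\pi(a)U_g\otimes w_g,&\text{if }g\in\Gamma_\pi,\\ 0,&\text{otherwise.}\end{cases}
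$$
For a unit vector $\xi\in H_\pi$, put $\vartheta_\xi:=(\omega_\xi\otimes\iota)\circ\Theta_\pi\colon B\to C_\pi$.

Given a representation $\tau$ of $C_\pi$ on $K_\tau$, we induce the covariant pair $(\pi\otimes1,U\otimes\tau(w))$ from $\Gamma_\pi$ to $\Gamma$. The resulting representation $\rho_{\pi,\tau}$ of $B$ is the minimal Stinespring dilation of $(\iota\otimes\tau)\circ\Theta_\pi$. It acts on the space
\begin{equation}\label{eq:induced}
\bigoplus_{g\in\Gamma/\Gamma_\pi}u_g(H_\pi\otimes K_\tau).
\end{equation}
We denote its kernel by $\Ind(\pi,\tau)$. The summands in~\eqref{eq:induced} are the isotypic components for $A$, so the commutant of $\rho_{\pi,\tau}(B)$ is isomorphic to $\tau(C_\pi)'$.

We call $(\pi,\tau)$ a \emph{Mackey pair} if $\tau$ is irreducible. In this case $\Ind(\pi,\tau)$ is primitive. Pairs are considered up to unitary equivalence and rescaling of $U$. The summand $u_g(H_\pi\otimes K_\tau)$ carries a Mackey pair $g(\pi,\tau)$, which consists of $\pi\circ\alpha_g^{-1}$, with implementing unitaries $U_{g^{-1}hg}$, and $h\mapsto\tau(w_{g^{-1}hg})$. This defines an action of $\Gamma$ on Mackey pairs, and $\Ind$ is constant on its orbits.

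By analogy with~\cite{CN1}, we define the \emph{fiber} $I_\pi$ of an ideal $I\subset B$ as the ideal of $C_\pi$ generated by the elements $(\omega\otimes\iota)\Theta_\pi(b)$, where $b\in I$ and $\omega\in B(H_\pi)_*$. Since the subspace $H_\pi\otimes K_\tau$ is cyclic, for every representation $\tau$ we have
\begin{equation}\label{eq:fiber}
I\subset\Ind(\pi,\tau)\iff(\iota\otimes\tau)\Theta_\pi(I)=0\iff\tau(I_\pi)=0.
\end{equation}
Let $\psi$ be a state on $C_\pi$ with GNS-representation $\tau_\psi$ and cyclic vector $\eta$. Then $\xi\otimes\eta$ is cyclic for $\rho_{\pi,\tau_\psi}$ and defines the state $\psi\circ\vartheta_\xi$. Hence
\begin{equation}\label{eq:fiber-state}
(\psi\circ\vartheta_\xi)(I)=0\iff\psi(I_\pi)=0.
\end{equation}

\begin{lemma}\label{lem:isotypic}
Let $(\pi_0,V)$ be a representation of $B$, and let $H_\pi\otimes K$ be the $\pi$-isotypic subspace of~$\pi_0$. Then there is a representation $\tau$ of $C_\pi$ on $K$ such that $V_g=U_g\otimes\tau(w_g)$ on this subspace for all $g\in\Gamma_\pi$. Every state on $B$ that extends $\omega_\xi\circ\pi$ equals $\psi\circ\vartheta_\xi$ for a unique state $\psi$ on $C_\pi$.
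\end{lemma}

\bp
For $g\in\Gamma_\pi$, the unitary $V_g$ preserves $H_\pi\otimes K$ and $(U_g^*\otimes1)V_g$ commutes with $\pi(A)\otimes1$. This defines a $\sigma$-representation on $K$. A boundary map for $(\pi_0(A),V)$ takes values in $\pi_0(A)'$, so it restricts to a boundary map for this $\sigma$-representation and $D=\C1$. The first claim now follows from Lemma~\ref{lem:boundary}.

For $g\notin\Gamma_\pi$, the unitary $V_g$ maps $H_\pi\otimes K$ to an orthogonal subspace. So the compression of the representation to $H_\pi\otimes K$ is $(\iota\otimes\tau)\circ\Theta_\pi$. The GNS-vector of a state extending $\omega_\xi\circ\pi$ generates a copy of $\pi$ under $A$ and has the form $\xi\otimes\eta$. We can therefore take $\psi:=\omega_\eta\circ\tau$. It is unique because $\vartheta_\xi$ has dense image.
\ep

\subsection{Inertia groups}
For $P\in\Prim A$, put
$$
\Gamma_P:=\{g\in\Gamma:\alpha_g(P)=P\}\quad\text{and}\quad N_P:=\bigcap\{\Gamma_\pi:\pi\text{ is irreducible},\ \ker\pi=P\}.
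$$
Then $N_P\subset\Gamma_P$ and $N_{\alpha_g(P)}=gN_Pg^{-1}$. We call an irreducible representation $\pi$ \emph{generic} if $\Gamma_\pi=N_{\ker\pi}$.

Let $D$ be a separable prime C$^*$-algebra. Its local multiplier algebra $\Ml(D)$ is the inductive limit of the algebras $M(J)$ over the nonzero ideals $J\subset D$. A faithful factor representation of $D$ is nondegenerate on every such $J$. It therefore extends to a faithful representation of $\Ml(D)$ with the same weak closure, which we denote by the same letter.

We need the following known dichotomy. An automorphism $\beta$ of $D$ is either implemented by a unitary in $\Ml(D)$ or satisfies Kishimoto's condition:
\begin{equation}\label{eq:kishimoto}
\inf\{\|xd\beta(x)\|:x\in D_0,\ x\ge0,\ \|x\|=1\}=0
\end{equation}
for all $d\in D$ and all nonzero hereditary subalgebras $D_0\subset D$. Indeed, if~\eqref{eq:kishimoto} fails, then by~\cite[Theorem~6.6]{OP}, see also~\cite[Theorem~2.13]{KM}, we have $\|\beta|_J-\Ad u\|<2$ for a nonzero invariant ideal $J$ and a unitary $u\in M(J)$. By the Kadison--Ringrose theorem~\cite[Section~8.7]{Ped2}, then $\beta|_J=(\Ad u)\circ\exp\delta$ for a $*$-derivation $\delta$ of $J$. Finally, $\delta$ is inner in $\Ml(J)=\Ml(D)$ by~\cite{Ped1}.

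\begin{prop}\label{prop:generic}
Every $P\in\Prim A$ is the kernel of a generic irreducible representation. The group $N_P$ consists of the elements of $\Gamma_P$ whose action on $A/P$ is implemented by a unitary in $\Ml(A/P)$.
\end{prop}

\bp
Put $D:=A/P$, and let $N\subset\Gamma_P$ be the set of elements implemented in $\Ml(D)$. Clearly $N\subset N_P$, so it suffices to find a faithful irreducible representation $\pi$ of $D$ with $\Gamma_\pi\subset N$.

Let $O$ be a nonempty open set of pure states of $D$. We claim that there is a nonzero hereditary subalgebra $D_0$ such that $O$ contains every pure state equal to $1$ at some positive contraction in~$D_0$. Take $\varphi_0\in O$. By excision~\cite{AAP} there is a positive element $y$ of norm one such that $\|ydy-\varphi_0(d)y^2\|$ is as small as we wish on a given finite set of elements $d$. Hence, for suitable $y$ and $\varepsilon>0$, every pure state with $\varphi(y)\ge1-\varepsilon$ lies in $O$. The hereditary subalgebra generated by $(y-1+\varepsilon)_+$ then has the required property.

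Let $d$ run through a countable dense subset of $D\setminus\{0\}$. For $g\in\Gamma_P\setminus N$ and $k\ge1$, consider the set of pure states $\varphi$ for which there is a positive contraction $x$ with
$$
\varphi(x)>1-1/k\quad\text{and}\quad\|xd\alpha_g(x)\|<1/k.
$$
It is open, and it is dense by the claim and~\eqref{eq:kishimoto}. The set of $\varphi$ whose GNS-representation satisfies $\|\pi_\varphi(d)\|>\|d\|/2$ is the set of pure states that do not vanish on a certain nonzero ideal. It is open, and it is dense because this ideal meets every $D_0$ nontrivially by primeness. Take $\varphi=\omega_\xi\circ\pi$ in the intersection of all these sets. Then $\pi$ is faithful.

Assume that $g\in\Gamma_\pi\setminus N$. For each $d$ we get elements $x_k$ with $\pi(x_k)\xi\to\xi$ and $x_kd\alpha_g(x_k)\to0$. Hence
$$
(\pi(d)U_g\xi,\xi)=\lim_k(\pi(d)U_g\pi(x_k)\xi,\pi(x_k)\xi)=\lim_k(\pi(x_kd\alpha_g(x_k))U_g\xi,\xi)=0.
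$$
As $\xi$ is cyclic, this gives $U_g\xi=0$, a contradiction.
\ep

For $g\in N_P$, fix implementing unitaries $v_g\in\Ml(A/P)$, with $v_e=1$. They are unique up to scalars, so $v_gv_h=\overline{\sigma_P(g,h)}v_{gh}$ for a cocycle $\sigma_P$. Put
$$
C_P:=C^*_r(N_P,\sigma_P).
$$
For a generic $\pi$ with kernel $P$ we always take $U_g=\pi(v_g)$. Then $C_\pi=C_P$ and $\Theta_\pi=(\pi\otimes\iota)\circ\Theta_P$, where
$$
\Theta_P\colon B\to\Ml(A/P)\otimes C_P
$$
maps $au_g$ to $(a+P)v_g\otimes w_g$ for $g\in N_P$ and to zero otherwise. Since $\pi$ is faithful on $\Ml(A/P)$, we see from~\eqref{eq:fiber} that $I_\pi$ depends only on $I$ and $P$, and $\Ind(\pi,\tau)$ only on $P$ and $J:=\ker\tau$. We denote these ideals by $I_P$ and $\Ind(P,J)$. This defines the map~\eqref{eq:intro}.

For $g\in\Gamma$, define an isomorphism $\Ad g\colon C_P\to C_{\alpha_g(P)}$ by $\alpha_g(v_h)\otimes(\Ad g)(w_h)=v_{ghg^{-1}}\otimes w_{ghg^{-1}}$. Then $g(\pi,\tau)=(\pi\circ\alpha_g^{-1},\tau\circ(\Ad g)^{-1})$ for generic $\pi$.

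\begin{lemma}\label{lem:measurable}
If $(\pi_x)_x$ is a measurable field of factor representations of $A$ over a standard probability space $(X,\mu)$, then the set $\{x:g\in N_{\ker\pi_x}\}$ is $\mu$-measurable for every $g\in\Gamma$.
\end{lemma}

\bp
Fix a dense sequence $(a_k)_k$ in $A$. The kernel of a representation $\pi$ determines, and is determined by, the point $n(\pi):=(\|\pi(a_k)\|)_k\in\R^\N$. For a pure state $\varphi$, we have $g\in\Gamma_{\pi_\varphi}$ if and only if $\|\varphi\circ\alpha_g-\varphi\circ\Ad u\|\le1$ for some $u$ in a fixed countable dense set of unitaries in the unitization of $A$. So the set of $\varphi$ with $g\notin\Gamma_{\pi_\varphi}$ is Borel. The map $\varphi\mapsto n(\pi_\varphi)$ has lower semicontinuous coordinates, hence the image of this set is analytic and therefore universally measurable. The preimage of this image under $x\mapsto n(\pi_x)$ is $\{x:g\notin N_{\ker\pi_x}\}$.
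\ep

\bigskip

\section{Restriction to a field of subgroups}\label{sec:fields}

In this section we allow $B=A\rtimes_{r,\sigma}\Gamma$ to be twisted by a $\T$-valued cocycle. We will need the cases $\sigma=1$ and $A=\C$.

\begin{defn}
Let $\rho=(\pi,V)$ be a representation of $B$ on $H$. A \emph{field of subgroups} for $\rho$ is a family $(z_g)_{g\in\Gamma}$ of commuting projections in $\pi(A)'$ such that
$$
z_e=1,\qquad z_{g^{-1}}=z_g,\qquad z_gz_h\le z_{gh},\qquad V_hz_gV_h^*=z_{hgh^{-1}}.
$$
We call it \emph{admissible} if $(\pi(A),V)$ has a boundary map whose image commutes with all $z_g$.
\end{defn}

Let $\Sub(\Gamma)\subset\{0,1\}^\Gamma$ be the compact space of subgroups. A field of subgroups is the same as an equivariant unital homomorphism $C(\Sub(\Gamma))\to\pi(A)'$, with $z_g$ the image of the characteristic function of $\{N:g\in N\}$. We denote this function by $z_g$ as well. By Lemma~\ref{lem:boundary}(1), a field contained in the center of $\pi(A)''$ is admissible.

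\begin{thm}\label{thm:restriction}
Assume $(z_g)_g$ is an admissible field of subgroups for a representation $\rho=(\pi,V)$ of $B$ on $H$. Then there is a completely positive contraction $E\colon B\to B(H)$ such that
$$
E(au_g)=z_g\pi(a)V_g.
$$
If $I\subset B$ is an ideal such that $E(I)=0$, then $\rho(I)=0$.
\end{thm}

We need some preparation for the proof. The space $H$ is a direct sum of separable subspaces that are invariant under $\pi(A)$, $V$, the field and the image of the boundary map. So we may assume that $H$ is separable. Consider the dilation $\tilde H$, and keep the notation $\pi$, $V$, $z_g$ for the operators on it. Let $\ZZ\subset\pi(A)'$ be the abelian von Neumann algebra on $\tilde H$ generated by $C(Y)$ and the projections~$z_g$. The group $\Gamma$ acts on it by $\beta_g:=\Ad V_g$. Put
$$
\ZZ_0:=\{f\in\ZZ:z_g\beta_g(f)=z_gf\ \text{for all}\ g\in\Gamma\}.
$$
This is a $\beta$-invariant von Neumann subalgebra. It contains every $z_h$, because $z_gz_{ghg^{-1}}=z_gz_h$. Its elements commute with the operators $z_g\pi(a)V_g$.

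\begin{lemma}\label{lem:day}
There is a sequence of finitely supported families $(f_s)_{s\in\Gamma}$ of positive elements of $\ZZ_0$ such that the corresponding elements
$$
k(g):=\sum_{s,t\in\Gamma}z_{gst^{-1}}f_t\beta_g(f_s)
$$
satisfy $k(e)=1$ and $0\le k(g)\le1$, and converge strongly to $1$ for every $g\in\Gamma$.
\end{lemma}

\bp
Identify $\ZZ_0$ with $L^\infty(X,\mu)$ for a probability measure $\mu$. For almost every $x$ the set $N_x:=\{g:z_g(x)=1\}$ is a subgroup. Let $\WW$ be the algebra of bounded maps $F\colon\Gamma\to\ZZ_0$ such that $z_gF(gs)=z_gF(s)$ for all $g$ and $s$. This condition says that $s\mapsto F(s)(x)$ is a function on $N_x\backslash\Gamma$. The group acts on $\WW$ by $(gF)(s):=\beta_g(F(g^{-1}s))$. By the definitions of $\ZZ_0$ and $\WW$ we have
\begin{equation}\label{eq:trivial-action}
z_g(gF)=z_gF.
\end{equation}

We first construct a mean. With $\mu_i$ as in~\eqref{eq:reiter}, define $m\colon\WW\to\ZZ$ by $m(F):=\lim_i\sum_s\mu_i(s)F(s)$, the weak$^*$ limit being taken along a free ultrafilter. This map is unital, positive and $\ZZ_0$-linear, and it is equivariant by~\eqref{eq:reiter}. By~\eqref{eq:trivial-action} we get
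$$
z_g\beta_g(m(F))=m(z_g(gF))=z_gm(F).
$$
Thus $m$ takes values in $\ZZ_0$, although the functions $\mu_i(s)$ need not lie there.

Next we use Day's convexity argument. Let $\PP$ be the convex set of finitely supported maps $\nu\colon\Gamma\to(\ZZ_0)_+$ with $\sum_s\nu(s)=1$, and put $m_\nu(F):=\sum_s\nu(s)F(s)$. We claim that $m$ is a pointwise weak$^*$ limit of such maps. Otherwise the Hahn--Banach theorem gives finitely many $F_j\in\WW$ and $h_j\in L^1(X,\mu)$ such that, with $h:=1+\sum_j|h_j|$ and $F:=\operatorname{Re}\sum_j(h_j/h)F_j$, we have
$$
\int h\,m(F)\,d\mu>\sup_{\nu\in\PP}\int h\,m_\nu(F)\,d\mu=\int h\,\sup_sF(s)\,d\mu.
$$
This is impossible, as $m(F)\le\sup_sF(s)$.

Put $(g\nu)(s):=\beta_g(\nu(g^{-1}s))$. Then $m_{g\nu}(F)=\beta_g(m_\nu(g^{-1}F))$, so $m_\nu\to m$ implies $m_{g\nu}\to m$. Enumerate $\Gamma$, and let $W\subset X\times\Gamma$ consist of the pairs $(x,s)$ such that $s$ is the first element of $N_xs$. Then $\WW=L^\infty(W)$. Let $\bar\nu_x$ be the image of the probability measure $s\mapsto\nu(s)(x)$ on $N_x\backslash\Gamma$. These measures form an element $\bar\nu\in L^1(W)$ whose pairing with $F$ is $\int m_\nu(F)\,d\mu$. We thus have a net in $\PP$ along which $\bar\nu-\overline{g\nu}\to0$ weakly in $L^1(W)$ for all $g$. Taking convex combinations, we obtain a sequence in $\PP$ along which $\|\bar\nu-\overline{g\nu}\|_1\to0$ for all $g$.

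For $\nu$ in this sequence put
$$
f_s:=\nu(s)\Big(\sum_tz_{ts^{-1}}\nu(t)\Big)^{-1/2},
$$
where $0/0=0$. Then $0\le f_s\le1$ and $\sum_{s\in c}f_s(x)=\bar\nu_x(c)^{1/2}$ for every $c\in N_x\backslash\Gamma$. The element $\beta_g(f_s)$ is given by the same formula with $\nu$ and $s$ replaced by $g\nu$ and $gs$. Hence
$$
k(g)(x)=\sum_{c\in N_x\backslash\Gamma}\bar\nu_x(c)^{1/2}\,\overline{g\nu}_x(c)^{1/2}.
$$
It follows that $k(e)=1$ and $0\le1-k(g)(x)\le\frac12\|\bar\nu_x-\overline{g\nu}_x\|_1$. So $k(g)\to1$ in $L^1(X,\mu)$, and hence strongly.
\ep

\bp[Proof of Theorem~\ref{thm:restriction}]
On $\tilde H$ we have a covariant representation of $A\otimes C(\Sub(\Gamma))\otimes C(Y)$. By amenability it defines a representation of the reduced crossed product, and hence of its subalgebra $(A\otimes C(\Sub(\Gamma)))\rtimes_{r,\sigma}\Gamma$. On this subalgebra $du_g\mapsto z_gdu_g$ is a completely positive contraction. Indeed, in the regular representation defined by a faithful representation of $A$ and a point $N\in\Sub(\Gamma)$, it is the compression to the block diagonal with respect to the partition of $\Gamma$ into the cosets $sN$, and these representations are jointly faithful. We thus get a completely positive contraction $\tilde E\colon B\to B(\tilde H)$ with $\tilde E(au_g)=z_g\pi(a)V_g$. Its restriction to the reducing subspace $H$ is~$E$.

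Assume now that $E(I)=0$, and take a unit vector $\xi\in H$. For $(f_s)_s$ as in Lemma~\ref{lem:day}, define a positive functional on $B$ by
$$
\theta(b):=\sum_{s,t}\big(\tilde E(u_t^*bu_s)V_s^*f_s\xi,V_t^*f_t\xi\big).
$$
The vectors $V_s^*f_s\xi=\beta_s^{-1}(f_s)V_s^*\xi$ lie in $\ZZ_0H$. The operators in $\tilde E(I)$ vanish on $H$ and commute with $\ZZ_0$, so $\theta(I)=0$. On the other hand, since $\tilde E(u_t^*au_gu_s)=z_{t^{-1}gs}V_t^*\pi(a)V_gV_s$, we have
$$
\theta(au_g)=(k(g)\pi(a)V_g\xi,\xi).
$$
As $k(e)=1$, the functionals $\theta$ are states, and by the lemma they converge weakly$^*$ to $\omega_\xi\circ\rho$. Hence $\omega_\xi\circ\rho$ vanishes on $I$.
\ep

\bigskip

\section{The ideal structure of reduced crossed products}\label{sec:main}

\subsection{The primitive spectrum as a set}
We return to the untwisted crossed product $B=A\rtimes_r\Gamma$.

\begin{thm}\label{thm:set}
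Assume a countable exact group $\Gamma$ acts on a separable C$^*$-algebra $A$. Then every primitive ideal of $A\rtimes_r\Gamma$ has the form $\Ind(P,J)$ for some $P\in\Prim A$ and $J\in\Prim C^*_r(N_P,\sigma_P)$. In particular, it is the kernel of the irreducible representation $\rho_{\pi,\tau}$ for a Mackey pair $(\pi,\tau)$.
\end{thm}

\bp
Let $\rho=(\pi_0,V)$ be an irreducible representation of $B$ on $H$ with kernel $I$. Following Sauvageot's strategy~\cite{Sau}, we start by disintegrating it.

\smallskip

\emph{Step 1: the field of inertia groups.} Consider the central decomposition $\pi_0=\int^\oplus_X\pi_x\,d\mu(x)$ on $H=\int^\oplus_XH_x\,d\mu(x)$. We may assume that the $\pi_x$ are pairwise disjoint factor representations~\cite[8.4.1]{Dix}. Their kernels $P_x$ are prime, hence primitive. Put $N_x:=N_{P_x}$.

The unitaries $V_g$ normalize the diagonal algebra. After discarding a null set, we therefore have a nonsingular action of $\Gamma$ on $X$ and a decomposition of $V_g$ into unitaries $V_{g,x}\colon H_x\to H_{gx}$ such that
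$$
V_{gh,x}=V_{g,hx}V_{h,x}\quad\text{and}\quad V_{g,x}\pi_x(a)V_{g,x}^*=\pi_{gx}(\alpha_g(a)),
$$
see~\cite[Section~IV.8]{Tak2}. It follows that $N_{gx}=gN_xg^{-1}$. If $g\in N_x$, then $\pi_x(v_g)$ implements $\alpha_g$ in $\pi_x$, so $\pi_{gx}\cong\pi_x$ and hence $gx=x$. By Lemma~\ref{lem:measurable}, the characteristic functions $z_g$ of the sets $\{x:g\in N_x\}$ define a field of subgroups. It lies in the center of $\pi_0(A)''$, so it is admissible. Let $E$ be the map given by Theorem~\ref{thm:restriction}.

On the algebraic crossed product define $E'_x(au_g):=\pi_x(a)V_{g,x}$ if $gx=x$, and $E'_x(au_g):=0$ otherwise. Take a refining sequence of finite Borel partitions $\{X_i\}_i$ of $X$ that separates points. For $b$ in the algebraic crossed product, the operators $\sum_i1_{X_i}\rho(b)1_{X_i}$ converge strongly to $\int^\oplus E'_x(b)\,d\mu(x)$. Hence $\|E'_x(b)\|\le\|\rho(b)\|$ almost everywhere. By separability, for almost every $x$ the map $E'_x$ extends to a contraction $B\to B(H_x)$ that vanishes on $I$. Let $E_x$ be its composition with the conditional expectation $B\to A\rtimes_rN_x$. Then $E(b)=\int^\oplus E_x(b)\,d\mu(x)$ for all $b\in B$.

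Let $(L_n)_n$ be a test sequence for $I$. By Theorem~\ref{thm:restriction} we have $E(L_n)\ne0$. The closed span of $E(L_n)H$ is invariant under $\pi_0(A)$ and $V$, so it equals $H$. If $(b_k)_k$ is dense in the unit ball of $L_n$, it follows that the operator $\sum_k2^{-k}E(b_k)E(b_k)^*$ is injective, and hence so are almost all its components. We can therefore fix a point $x$ as above such that
\begin{equation}\label{eq:total}
E_x(L_n)H_x\ \text{is total in}\ H_x\ne0\ \text{for all}\ n.
\end{equation}

\emph{Step 2: splitting off the twisted group algebra.} Put $P:=P_x$ and $M:=\Ml(A/P)$. The unitaries $\pi_x(v_g)^*V_{g,x}$, $g\in N_P$, form a $\sigma_P$-representation in $\pi_x(A)'=\pi_x(M)'$. The restriction of $E'_x$ to $A\rtimes_rN_P$ is a representation, so it has a boundary map. This map takes values in $\pi_x(M)'$, hence it is also a boundary map for $\pi_x(M)$ and our $\sigma_P$-representation. By Lemma~\ref{lem:boundary}(2) we get a representation $\tau_x$ of $C_P$ with $\tau_x(w_g)=\pi_x(v_g)^*V_{g,x}$, and a homomorphism
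$$
m\colon M\otimes\tau_x(C_P)\to B(H_x),\qquad m(d\otimes c)=\pi_x(d)c.
$$
Since $\pi_x(M)''$ is a factor, $m$ is injective on the algebraic tensor product. By minimality of the spatial norm it is then isometric~\cite[Section~IV.4]{Tak2}. By construction,
\begin{equation}\label{eq:Ex}
E_x=m\circ(\iota\otimes\tau_x)\circ\Theta_P.
\end{equation}

We claim that $\tau_x(I_P)=0$. Take a generic $\pi$ with kernel $P$, a unit vector $\xi\in H_\pi$ and a state $\psi$ on $\tau_x(C_P)$. As $m$ is isometric, there is a state $\omega$ on $B(H_x)$ such that $\omega\circ m=(\omega_\xi\circ\pi)\otimes\psi$. The contractive functional $\omega\circ E'_x$ extends $\omega_\xi\circ\pi$, so it is a state. By Lemma~\ref{lem:isotypic} it equals $\psi'\circ\vartheta_\xi$ for a state $\psi'$ on $C_\pi=C_P$. Evaluating on $au_g$ for $g\in N_P$, we see that $\psi'=\psi\circ\tau_x$. Since $E'_x(I)=0$, by~\eqref{eq:fiber-state} we get $\psi(\tau_x(I_P))=0$. This proves the claim.

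\smallskip

\emph{Step 3: choosing an irreducible representation.} The ideals $\tau_x((L_n)_P)$ are essential in $\tau_x(C_P)$. Indeed, assume $c\in\tau_x(C_P)$ annihilates $\tau_x((L_n)_P)$. For $b\in L_n$, the element $(1\otimes c)(\pi\otimes\tau_x)\Theta_P(b)$ is killed by all slice maps $\omega\otimes\iota$, $\omega\in B(H_\pi)_*$, so it is zero. By~\eqref{eq:Ex} we get $cE_x(L_n)=0$, and then $c=0$ by~\eqref{eq:total}.

By (F1) there is an irreducible representation $\tau\prec\tau_x$ of $C_P$ that vanishes on none of the ideals $(L_n)_P$. By Step~2 it vanishes on $I_P$. So, by~\eqref{eq:fiber}, the ideal $\Ind(\pi,\tau)$ contains $I$ and contains no~$L_n$. Therefore $\Ind(\pi,\tau)=I$.
\ep

\begin{remark}
The theorem fails for every nonexact group $\Gamma$. In this case there are a separable C$^*$-algebra $A$ and an ideal $A_0$ such that the kernel $K$ of $A\otimes C^*_r(\Gamma)\to(A/A_0)\otimes C^*_r(\Gamma)$ is strictly larger than $A_0\otimes C^*_r(\Gamma)$. Some primitive ideal then contains $A_0\otimes C^*_r(\Gamma)$ but not $K$. For the trivial action, no ideal $\Ind(\pi,\tau)=\ker(\pi\otimes\tau)$ has this property.

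Discreteness is also essential. The crossed product of an irrational rotation algebra by the gauge action of $\T^2$ is the algebra of compact operators. Its only irreducible representation restricts to a representation of type II$_1$ of the rotation algebra.\ee
\end{remark}

\subsection{The Jacobson topology}
Fix an irreducible representation $\pi$ of $A$, not necessarily generic, and a unit vector $\xi\in H_\pi$. For every $g\in\Gamma_\pi$, choose $a_g\in A$ such that $(\pi(a_g)U_g\xi,\xi)=1$. Thus $\vartheta_\xi(a_gu_g)=w_g$.

\begin{defn}
Let $\Omega$ be a set of Mackey pairs. A state $\psi$ on $C_\pi$ is a \emph{limit state of $\Omega$ at $\xi$} if there are pairs $(\pi_n,\tau_n)\in\Omega$ and unit vectors $\xi_n\in H_{\pi_n}$ and $\eta_n\in K_{\tau_n}$ such that
\begin{align}
(\pi_n(a)\xi_n,\xi_n)&\to(\pi(a)\xi,\xi)&&\text{for all}\ a\in A,\label{eq:lim1}\\
(\pi_n(a_g)U_{n,g}\xi_n,\xi_n)\,(\tau_n(w_{n,g})\eta_n,\eta_n)&\to\psi(w_g)&&\text{for all}\ g\in\Gamma_\pi.\label{eq:lim2}
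\end{align}
Here $U_{n,g}$ and $w_{n,g}$ are the unitaries associated with $\pi_n$, and both are set to zero for $g\notin\Gamma_{\pi_n}$.
\end{defn}

By Lemma~\ref{lem:isotypic}, condition~\eqref{eq:lim1} implies that every cluster point of the states $\omega_{\eta_n}\circ\tau_n\circ\vartheta_{\xi_n}$ on $B$ has the form $\psi'\circ\vartheta_\xi$. So the two conditions together say that these states converge to $\psi\circ\vartheta_\xi$. In particular, the definition does not depend on the choice of $a_g$. By~\eqref{eq:fiber-state} we also see that
\begin{equation}\label{eq:limit-kills}
\psi(I_\pi)=0\quad\text{whenever}\quad I\subset\Ind(\pi',\tau')\ \text{for all}\ (\pi',\tau')\in\Omega.
\end{equation}

\begin{thm}\label{thm:top}
Assume a countable exact group $\Gamma$ acts on a separable C$^*$-algebra $A$. Let $\Omega$ be a $\Gamma$-invariant set of Mackey pairs, $(\pi,\tau)$ be a Mackey pair and $\xi\in H_\pi$ be a unit vector. Then the following conditions are equivalent:
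\begin{enumerate}
\item $\Ind(\pi,\tau)$ lies in the closure of $\Ind\Omega$ in $\Prim(A\rtimes_r\Gamma)$;
\item $\tau\prec\bigoplus_\psi\tau_\psi$, where $\psi$ runs through the limit states of $\Omega$ at $\xi$;
\item $\tau\prec\tau_\psi$ for some limit state $\psi$ of $\Omega$ at $\xi$.
\end{enumerate}
\end{thm}

Since primitive ideal spaces are $T_0$, the case where $\Omega$ is a single orbit also determines when two Mackey pairs define the same ideal.

\bp
Clearly (3) implies (2), and (2) implies (1) by~\eqref{eq:limit-kills} and~\eqref{eq:fiber}. Assume that (1) holds.

\smallskip

\emph{Step 1: the two tensor factors.} Let $\rho=(\pi_0,V)$ be the direct sum of the representations $\rho_{\pi',\tau'}$ over $(\pi',\tau')\in\Omega$. By~\eqref{eq:induced} it acts on
$$
H=\bigoplus_{j\in\JJ}H_j\otimes K_j,
$$
where $\JJ$ is a $\Gamma$-set and the $j$th summand carries a pair $(\pi_j,\tau_j)\in\Omega$. The unitary $V_g$ maps $H_j\otimes K_j$ onto $H_{gj}\otimes K_{gj}$ by a tensor product of two unitaries. The stabilizer of $j$ is $\Gamma_{\pi_j}$, and it acts on $H_j\otimes K_j$ by $U_{j,g}\otimes\tau_j(w_{j,g})$. Consider the commuting algebras
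$$
\DD_1:=\prod_jB(H_j)\otimes1\quad\text{and}\quad\DD_2:=\prod_j1\otimes B(K_j).
$$
They are normalized by $V$ and have the common center $\ell^\infty(\JJ)$, and $\pi_0(A)\subset\DD_1$. Let $z_g\in\ell^\infty(\JJ)$ be the characteristic function of $\{j:gj=j\}$, and put
$$
S_g:=(U_{j,g}\otimes1)_j\in\DD_1,\qquad T_g:=(1\otimes\tau_j(w_{j,g}))_j\in\DD_2,
$$
with zero components where $gj\ne j$. These are unitaries on $z_gH$, and
$$
z_gV_g=S_gT_g,\qquad T_gT_h=c(g,h)T_{gh},\qquad S_gS_h=\overline{c(g,h)}S_{gh}
$$
for some $c(g,h)\in\ell^\infty(\JJ)$ with $|c(g,h)|=z_gz_h$. A tensor product of unitaries determines its factors up to scalars, so $V_hT_gV_h^*\in\ell^\infty(\JJ)T_{hgh^{-1}}$.

The representations $\pi_j$ with $j$ in one orbit are pairwise inequivalent. So the direct sum of boundary maps for the representations $\rho_{\pi',\tau'}$ is a boundary map $\Phi$ for $(\pi_0(A),V)$ with values in~$\DD_2$. As its image commutes with $S_g$, we have $T_g\Phi(f)=\Phi(g\cdot f)T_g$.

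\smallskip

\emph{Step 2: passing to the fiber at $\pi$.} Consider the universal representation of the C$^*$-algebra $B(H)$, and let $H_\pi\otimes K$ be its $\pi$-isotypic subspace for $\pi_0(A)$. The algebra $\DD_2$ commutes with $\pi_0(A)$, so it acts on $K$. Denote the image of $T_g$ in $B(K)$ by $t_g$, and keep the notation $z_g$ and $\Phi$ for the other images. Apply Lemma~\ref{lem:isotypic} to the essential subspace of $\pi_0(A)$. We find that, for $g\in\Gamma_\pi$, the operator $V_g$ acts on $H_\pi\otimes K$ as $U_g\otimes\tau_0(w_g)$, where $\tau_0$ is a representation of $C_\pi$. Then $S_g=T_g^*V_g$ acts as $U_g\otimes s_g$, where $s_g:=t_g^*\tau_0(w_g)$.

For a unit vector $\eta\in K_\tau$, the state $\omega_\eta\circ\tau\circ\vartheta_\xi$ vanishes on $\ker\rho$ by (1). It therefore extends to a state of $B(H)$, which is defined by a vector in $\xi\otimes K$. Hence $\tau$ is a subrepresentation of $\tau_0$.

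Let $\CC_1\subset B(K)$ be the C$^*$-algebra generated by the image of $\ell^\infty(\JJ)$ and the elements $s_g$, $g\in\Gamma_\pi$. Let $\CC_2$ be generated by the image of $\ell^\infty(\JJ)$, the set $\Phi(C(Y))$ and the elements $t_g$, $g\in\Gamma_\pi$. These two algebras commute. The algebra $\CC$ they generate is also generated by $\CC_2$ and the elements $z_g\tau_0(w_g)$, so it is normalized by the unitaries $\tau_0(w_h)$. The projections $(z_g)_{g\in\Gamma_\pi}$ form an admissible field of subgroups of $\Gamma_\pi$ for $\tau_0$. Theorem~\ref{thm:restriction} gives a completely positive map
$$
E\colon C_\pi\to\CC,\qquad E(w_g)=z_g\tau_0(w_g)=s_gt_g.
$$

Let $(J_n)_n$ be a test sequence for $\ker\tau\subset C_\pi$. We claim that there is an irreducible representation $\kappa$ of $\CC$ such that
\begin{equation}\label{eq:kappa}
\kappa(E(J_n))\ne0\quad\text{for all}\ n.
\end{equation}
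To see this, choose an irreducible representation $\varrho$ of $C^*(\CC,\tau_0(C_\pi))$ such that $\varrho\circ\tau_0$ contains $\tau$. The field $(\varrho(z_g))_g$ is admissible for $\varrho\circ\tau_0$, with boundary map $\varrho\circ\Phi$. Hence $\varrho(E(J_n))\ne0$ by Theorem~\ref{thm:restriction}. The ideal of $\varrho(\CC)$ generated by this set is normalized by the unitaries $\varrho(\tau_0(w_h))$. By irreducibility of $\varrho$ it acts nondegenerately, so it is essential. The claim now follows from (F1).

\smallskip

\emph{Step 3: separating the factors.} In the representation $\kappa$, the central algebra $\ell^\infty(\JJ)$ acts by a character $\chi$. Consider the subgroup $\Lambda:=\{g\in\Gamma_\pi:\chi(z_g)=1\}$. The maps $g\mapsto\kappa(s_g)$ and $g\mapsto\kappa(t_g)$ vanish outside $\Lambda$. On $\Lambda$ they are commuting projective representations, and the product of their cocycles is the cocycle $\sigma$ of $C_\pi$.

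Put $R_i:=\kappa(\CC_i)$, and let $R_0\subset R_2$ be generated by the elements $\kappa(t_g)$. The map $\kappa\circ\Phi$ is a boundary map for $(R_1,\kappa(t))$. By Lemma~\ref{lem:boundary}(2), multiplication extends to a homomorphism $m\colon R_1\otimes R_0\to\kappa(\CC)$. Similarly, the $\sigma$-representation $\kappa(s)\otimes\kappa(t)$ of $\Lambda$ has the boundary map $1\otimes(\kappa\circ\Phi)$, so it defines a representation of $C^*_r(\Lambda,\sigma)$. Composing it with the conditional expectation $C_\pi\to C^*_r(\Lambda,\sigma)$, we get a unital completely positive map
$$
F\colon C_\pi\to R_1\otimes R_0\subset R_1\otimes R_2,\qquad F(w_g)=\kappa(s_g)\otimes\kappa(t_g).
$$
Since $m\circ F=\kappa\circ E$, by~\eqref{eq:kappa} there are positive elements $y_n\in J_n$ such that $F(y_n)\ne0$.

The algebras $R_1$ and $R_2$ are separable. They commute and together act irreducibly, so they generate factors and are therefore prime. Hence they have faithful irreducible representations, on spaces $K'_1$ and $K'_2$. For each $n$, the map $(\zeta_1,\zeta_2)\mapsto F(y_n)(\zeta_1\otimes\zeta_2)$ on $K'_1\times K'_2$ is bounded, bilinear and nonzero. So it is nonzero on a dense open set. By the Baire theorem we can choose unit vectors $\zeta_1$ and $\zeta_2$ at which none of these maps vanishes. The state $\psi:=\omega_{\zeta_1\otimes\zeta_2}\circ F$ then satisfies $\psi(y_n)>0$ for all $n$. Thus $\ker\tau_\psi$ contains no $J_n$, that is, $\tau\prec\tau_\psi$.

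\smallskip

\emph{Step 4: $\psi$ is a limit state.} Consider the C$^*$-subalgebra of $\DD_1$ generated by $\pi_0(A)$, $\ell^\infty(\JJ)$ and the elements $S_g$, $g\in\Gamma_\pi$. Its action on $H_\pi\otimes K$ maps it into $B(H_\pi)\otimes\CC_1$. It therefore acts on $H_\pi\otimes K'_1$, with
$$
\pi_0(a)\mapsto\pi(a)\otimes1\quad\text{and}\quad S_g\mapsto U_g\otimes\kappa(s_g).
$$
This representation is irreducible. So $\xi\otimes\zeta_1$ defines a pure state, which we extend to a pure state $\theta_1$ of $\DD_1$. In the same way $\zeta_2$ defines a pure state on the preimage of $\CC_2$ in $\DD_2$, which we extend to a pure state $\theta_2$ of $\DD_2$. Both $\theta_1$ and $\theta_2$ restrict to $\chi$ on $\ell^\infty(\JJ)$, and
\begin{equation}\label{eq:thetas}
\theta_1\circ\pi_0=\omega_\xi\circ\pi,\qquad\theta_1(\pi_0(a_g)S_g)\,\theta_2(T_g)=\psi(w_g)\quad(g\in\Gamma_\pi).
\end{equation}

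Let $O_i$ be a weak$^*$ neighbourhood of $\theta_i$. Let $\JJ_i$ be the set of $j$ such that $O_i$ contains a vector state of the $j$th factor of $\DD_i$. If $\chi(1_{\JJ_i})=0$, then by (F3) the state $\theta_i$ is a limit of vector states of the factors with $j\notin\JJ_i$, which contradicts the definition of $\JJ_i$. Hence $\chi(1_{\JJ_1})=\chi(1_{\JJ_2})=1$, and so $\JJ_1\cap\JJ_2\ne\emptyset$. In other words, $\theta_1$ and $\theta_2$ can be approximated by vector states on $H_j$ and $K_j$ with the same index $j$. Since $A$ is separable and $\Gamma_\pi$ is countable, \eqref{eq:thetas} now gives sequences satisfying~\eqref{eq:lim1} and~\eqref{eq:lim2}. This proves (3).
\ep

The first factor in~\eqref{eq:lim2} cannot be omitted even for finite groups and type I algebras.

\begin{example}
Let $U$ be a unitary representation of $\Gamma$ on $\C^d$. Let $A$ be the algebra of sequences of $d\times d$ matrices that converge to a scalar, with the action $\Ad U$. Its irreducible representations are the evaluations $\pi_n$, $n\in\N\cup\{\infty\}$. Whatever $U$ is, all stabilizers equal $\Gamma$ and all cocycles are trivial. Take $\Omega:=\{(\pi_n,\tau'):n\in\N\}$ for a fixed $\tau'$. The limit states at $\pi_\infty$ are the products of vector states of $U$ and limits of vector states of $\tau'$. Hence $\Ind(\pi_\infty,\tau)$ lies in the closure of $\Ind\Omega$ if and only if $\tau\prec U\otimes\tau'$. For $\Gamma=\Z/2\Z$ and $d=2$, the space $\Prim B$ is Hausdorff when $U$ is trivial and is not Hausdorff when $U$ is the regular representation.\ee
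\end{example}

This factor does disappear when we stay over one point of $\Prim A$.

\begin{lemma}\label{lem:same-kernel}
Assume that $\pi$ and all $\pi_n$ are generic with the same kernel $P$ and that~\eqref{eq:lim1} holds. Then~\eqref{eq:lim2} holds if and only if $\omega_{\eta_n}\circ\tau_n\to\psi$ weakly$^*$ on $C_P$.
\end{lemma}

\bp
On every nonzero ideal $J\subset A/P$ the functional $\omega_\xi\circ\pi$ is a state, so it has a unique extension to a state on $M(J)$. Hence~\eqref{eq:lim1} holds for all $a\in\Ml(A/P)$. Taking $a=(a_g+P)v_g$, we see that the first factor in~\eqref{eq:lim2} tends to $1$.
\ep

\subsection{The lattice of ideals}
Consider a family $J=(J_P)_{P\in\Prim A}$ of ideals $J_P\subset C_P$. Let $\Omega_J$ be the set of Mackey pairs $(\pi,\tau)$ such that $\pi$ is generic and $\tau(J_{\ker\pi})=0$. We call $J$ \emph{invariant} if $(\Ad g)(J_P)=J_{\alpha_g(P)}$ for all $g$ and $P$, equivalently, if $\Omega_J$ is invariant. We call it \emph{closed} if, for every generic $\pi$ and every unit vector $\xi\in H_\pi$, the limit states of $\Omega_J$ at $\xi$ vanish on $J_{\ker\pi}$.

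\begin{cor}\label{cor:lattice}
The map $I\mapsto(I_P)_P$ is an order isomorphism of the lattice of ideals of $A\rtimes_r\Gamma$ onto the set of closed invariant families. The inverse map is $(J_P)_P\mapsto\bigcap_P\Ind(P,J_P)$.
\end{cor}

\bp
If $J=(I_P)_P$, then by~\eqref{eq:fiber} the set $\Omega_J$ consists of the pairs with generic $\pi$ such that $I\subset\Ind(\pi,\tau)$. So $J$ is invariant, and it is closed by~\eqref{eq:limit-kills}. By Theorem~\ref{thm:set}, $I$ is the intersection of the ideals in $\Ind\Omega_J$, which equals $\bigcap_P\Ind(P,J_P)$.

Conversely, let $J$ be closed and invariant, and let $I$ be the intersection of the ideals in $\Ind\Omega_J$. Take a generic $\pi$ with kernel $P$ and an irreducible representation $\tau$ of $C_P$. By~\eqref{eq:fiber}, we have $\tau(I_P)=0$ if and only if $\Ind(\pi,\tau)$ lies in the closure of $\Ind\Omega_J$. By Theorem~\ref{thm:top} and closedness of~$J$, this happens if and only if $\tau(J_P)=0$. Hence $I_P=J_P$. Both maps clearly preserve inclusions.
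\ep

\begin{remark}
The reduced C$^*$-algebra of a separable Fell bundle over $\Gamma$ is Morita equivalent to the reduced crossed product of a separable C$^*$-algebra by $\Gamma$~\cite{Qui,Aba}. Our results therefore cover twisted and partial crossed products by exact groups. They also cover all separable C$^*$-algebras with an action of $\T^k$, including the C$^*$-algebras of countable self-similar $k$-graphs; in this case $A$ is the crossed product by $\T^k$ and $\Gamma=\Z^k$. We do not attempt to translate the answer into graph-theoretic terms.\ee
\end{remark}

\bigskip

\section{Applications}\label{sec:appl}

\subsection{Simple coefficient algebras and group extensions}
If $A$ is simple, then $\Ml(A)=M(A)$, and every family is closed by Lemma~\ref{lem:same-kernel}. So Corollary~\ref{cor:lattice} takes the following form. Note that the quotient $\Gamma/N$ here need not be exact.

\begin{cor}
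Assume a countable exact group $\Gamma$ acts on a simple separable C$^*$-algebra $A$. Let $N$ be the group of elements that act by inner automorphisms, and $\sigma$ be the associated cocycle. Then the lattice of ideals of $A\rtimes_r\Gamma$ is isomorphic to the lattice of $\Gamma$-invariant ideals of $C^*_r(N,\sigma)$.
\end{cor}

The next result says that Mackey's normal subgroup analysis is exhaustive up to weak equivalence, with no assumptions on the normal subgroup.

\begin{cor}
Let $G$ be a countable group and $N\subset G$ be a normal subgroup such that $G/N$ is exact. Then every primitive ideal of $C^*_r(G)$ is the kernel of an irreducible representation whose restriction to $N$ is a direct sum of irreducible representations.
\end{cor}

\bp
The algebra $C^*_r(G)$ is a reduced twisted crossed product of $C^*_r(N)$ by $G/N$~\cite{Bed}. By the stabilization trick~\cite{PR}, after tensoring with the compact operators the inclusion $C^*_r(N)\subset C^*_r(G)$ takes the form $A\subset A\rtimes_r(G/N)$. Now apply Theorem~\ref{thm:set} and~\eqref{eq:induced}.
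\ep

\subsection{Torsion-free hyperbolic groups}
For $P\in\Prim A$, put $Q_P:=\bigcap_{g\in\Gamma}\alpha_g(P)$. These ideals parameterize the quasi-orbits in $\Prim A$, and $A\cap\Ind(P,J)=Q_P$ for every $J\ne C_P$. The ideal $\Ind(P,0)$ is the kernel of the regular representation of $B$ defined by a representation of $A$ with kernel $P$. By exactness it follows that
\begin{equation}\label{eq:dynamical}
\Ind(P,0)=Q_P\rtimes_r\Gamma.
\end{equation}

We call $P$ a \emph{cycle} if $N_P\cong\Z$ and $P$ is isolated in its orbit, that is, $\bigcap_{g\notin\Gamma_P}\alpha_g(P)\not\subset P$. If $N_P\cong\Z$, then $C_P\cong C(\T)$, and we write $\Ind(P,z)$ for the primitive ideal defined by $z\in\T$.

\begin{thm}\label{thm:hyperbolic}
Assume a torsion-free hyperbolic group $\Gamma$ acts on a separable C$^*$-algebra $A$. Then $\Prim(A\rtimes_r\Gamma)$ is, as a set, the disjoint union of
\begin{itemize}
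\item[(i)] the points $Q_P\rtimes_r\Gamma$, one for each quasi-orbit that contains no cycle;
\item[(ii)] the sets $\{\Ind(P,z):z\in\T\}$, one for each orbit of cycles, each homeomorphic to a circle.
\end{itemize}
In particular, every ideal of $A\rtimes_r\Gamma$ is generated by an invariant ideal of $A$ if and only if there are no cycles.
\end{thm}

\bp
The group $\Gamma$ is exact~\cite[Section~5.3]{BO}. Every nontrivial cyclic subgroup lies in a unique maximal cyclic subgroup, and the latter is malnormal. Every noncyclic subgroup is nonelementary and torsion-free, hence C$^*$-simple~\cite[Theorem~2.35]{DGO}, and then all its reduced twisted C$^*$-algebras are simple~\cite{BK}. Fix $P$, a generic $\pi$ with kernel $P$ and a unit vector $\xi\in H_\pi$.

\smallskip

Assume first that $P$ is not a cycle. We claim that $I:=\Ind(\pi,\tau)$ equals $Q_P\rtimes_r\Gamma$ for every irreducible $\tau$. If $N_P\not\cong\Z$, then $C_P$ is simple and this is~\eqref{eq:dynamical}. Otherwise let $Z$ be the maximal cyclic subgroup containing $N_P$. It contains $\Gamma_P$, since $\Gamma_P$ normalizes $N_P$. The $Z$-orbit of $P$ is finite, so none of its other points is contained in $P$. As $P$ is prime and not isolated in its orbit, we get $\bigcap_{g\notin Z}\alpha_g(P)\subset P$. By (F3), the state $\omega_\xi\circ\pi$ is then a limit of vector states of the representations $\pi\circ\alpha_g^{-1}$ with $g\notin Z$. Their stabilizers $gN_Pg^{-1}$ meet $N_P$ trivially. Hence the canonical trace on $C_P$ is a limit state of the orbit of $(\pi,\tau)$. By~\eqref{eq:limit-kills} we get $I_P=0$, so $I\subset\Ind(P,0)\subset I$. This proves the claim.

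\smallskip

Assume next that $P$ is a cycle. Write $\Gamma_P=\langle h\rangle$ and $N_P=\langle h^m\rangle$, and choose $v_{h^{mk}}=v^k$, so that $\sigma_P=1$. The unitaries $\alpha_h(v)$ and $v$ implement the same automorphism, so $\alpha_h(v)=\gamma v$ for some $\gamma\in\T$. We have $\gamma^m=1$, because $\alpha_h^m=\Ad v$ fixes $v$. Thus $\Gamma_P$ acts on $\Prim C_P=\T$ through the finite group of rotations $\langle\gamma\rangle$.

For $F\subset\T$, let $\Omega$ be the $\Gamma$-saturation of $\{(\pi,z):z\in F\}$. The state $\omega_\xi\circ\pi$ does not vanish on $\bigcap_{g\notin\Gamma_P}\alpha_g(P)$. So for pairs in $\Omega$ satisfying~\eqref{eq:lim1} we eventually have $\ker\pi_n=P$. By Lemma~\ref{lem:same-kernel}, the limit states of $\Omega$ at $\xi$ are the evaluations at the points of $\langle\gamma\rangle\bar F$. Theorem~\ref{thm:top} now shows that $z\mapsto\Ind(P,z)$ defines a homeomorphism of $\T/\langle\gamma\rangle$ onto its image. By~\eqref{eq:dynamical}, this circle is dense in the hull of $Q_P\rtimes_r\Gamma$. A circle is not an irreducible space, so $Q_P\rtimes_r\Gamma$ is not primitive. By the first part of the proof, every $P'$ with $Q_{P'}=Q_P$ is therefore a cycle.

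Such a $P'$ lies in the orbit of $P$. Indeed, the ideal $L:=\bigcap_{g\notin\Gamma_{P'}}\alpha_g(P')$ satisfies $L\cap P'=Q_P$ and $L\not\subset Q_P$. Hence $L\not\subset\alpha_g(P)$ for some $g$, and then $P'\subset\alpha_g(P)$ by primeness. By symmetry, $P\subset\alpha_{g'}(P')\subset\alpha_{g'g}(P)$ for some $g'$. Since $P$ is isolated in its orbit, this forces $g'g\in\Gamma_P$, so $P=\alpha_{g'}(P')$.

\smallskip

Together with Theorem~\ref{thm:set} this gives the description of the primitive spectrum. The ideals in~(ii) are not generated by their intersections with $A$, since $Q_P\rtimes_r\Gamma$ is not primitive for a cycle~$P$. On the other hand, by exactness, $A_0\rtimes_r\Gamma$ consists of the elements with all Fourier coefficients in the invariant ideal $A_0$. So ideals of this form are closed under intersections, and the last statement follows.
\ep

\subsection{Representatives of quasi-orbits}
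Theorem~\ref{thm:set} needs only one irreducible representation of $A$ for each primitive ideal. In Theorem~\ref{thm:hyperbolic}, one primitive ideal from each quasi-orbit is enough. Christensen and Neshveyev ask in~\cite[Question~1.10]{CN4} whether, for an amenable second countable Hausdorff \'etale groupoid, induction from a set of units that meets every quasi-orbit gives all primitive ideals. They also ask whether induction from a set with very dense image in the quasi-orbit space gives a very dense set of primitive ideals. Here a subset is called very dense if its intersection with every closed set is dense in that set. Both answers are negative.

\begin{prop}
There are a minimal action of a finitely generated amenable group $\Gamma$ on the Cantor set $X$ and a point $x\in X$ such that the ideals $\Ind(x,J)$, $J\in\Prim C^*(\Gamma_x)$, do not form a very dense subset of $\Prim(C(X)\rtimes\Gamma)$.
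\end{prop}

\bp
Let $X:=\{0,1\}^\N$ and $y:=000\dots$. Let $s$ be the homeomorphism that changes the first digit. Let $a$, resp.~$b$, change the digit following the first $1$ if the number of leading zeros is even, resp.~odd, and fix all other points. The group $\Gamma:=\langle s,a,b\rangle$ is the Grigorchuk group defined by the sequence $0101\dots$. It has subexponential growth and acts transitively on the words of each length~\cite{Gri}. So it is amenable and acts minimally.

For $p\in X$, let $\Gamma_p^\circ$ be the group of elements that fix a neighbourhood of $p$ pointwise. By the Baire theorem there is a point $x$ outside the boundaries of all the fixed point sets $\Fix(g)$. Then $\Gamma_x=\Gamma_x^\circ$. Let $I$ be the ideal generated by the elements $h(1-u_g)$, where $g\in\Gamma$ and $h\in C(X)$ is supported in the interior of $\Fix(g)$. Put $f:=(1-u_a)(1-u_b)$.

If $I\subset\Ind(x,J)$, then $1-w_g\in J$ for all $g\in\Gamma_x^\circ=\Gamma_x$. So $\Ind(x,J)$ is the kernel of the permutation representation on $\ell^2(\Gamma x)$. This kernel contains $f$, because $a$ and $b$ commute and every point of $X$ is fixed by one of them.

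On the other hand, consider the representation on $\ell^2(\Gamma/\Gamma_y^\circ)$ in which $\Gamma$ acts by translations and $h\in C(X)$ acts at $g\Gamma_y^\circ$ by $h(gy)$. It vanishes on $I$. It does not vanish on $f$, since none of $a$, $b$, $ab$ lies in $\Gamma_y^\circ$. Hence some primitive ideal contains $I$ but not $f$. So the ideals $\Ind(x,J)$ that contain $I$ are not dense in the hull of $I$.
\ep

The element $f$ is a singular element of the kind familiar from the theory of non-Hausdorff groupoids. As far as we know, its use for this group goes back to Nekrashevych, see~\cite{SS}.

\bigskip

\end{document}
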